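# Tight Approximation Bounds for Submodular Welfare with Demand Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the submodular welfare problem, $m$ items are divided among $n$ bidders with monotone submodular valuations so as to maximize the total value. With value queries, the best possible approximation ratio is $1-e^{-1}$. With demand queries, the best possible ratio has been open since Feige and Vondrák improved on $1-e^{-1}$ by roughly $10^{-5}$ in 2006.

We show that this ratio is exactly the integrality gap $\alpha$ of the configuration LP. We give a polynomial-time $(\alpha-\varepsilon)$-approximation, and we prove unconditionally that ratio $\alpha+\varepsilon$ requires exponentially many demand queries. Both statements also hold when each item comes in $\ell$ copies, and for each fixed number of bidders.

We do not obtain a closed form for $\alpha$. We show that it can be computed to any precision and that $\alpha>0.655$. With a known gap example, this narrows the range for the optimal ratio from about $[0.632,0.816]$ to about $[0.655,0.782]$.

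## 1 Introduction

Many covering and allocation problems are solved by sampling from a linear program and resolving collisions. If an element can be used $\ell$ times, this retains the fraction
$$\rho_\ell=\tfrac1\ell\,\mathbb E\big[\min\{\ell,\mathrm{Poi}(\ell)\}\big]=1-\frac{\ell^\ell e^{-\ell}}{\ell!}$$
of the LP value. Barman, Fawzi, Ghoshal and Gürpınar [3] showed that this Poisson bound is the approximation threshold of maximum $\ell$-multi-coverage, under the Unique Games Conjecture. They also pointed to combinatorial auctions as a natural setting for their problem.

Multi-coverage is in fact an auction. Given sets $T_1,T_2,\dots$, let each of $k$ bidders value a bundle $A$ at $\max_s|A\cap T_s|$, and supply $\ell$ copies of each element. The optimal welfare is the best $\ell$-coverage by $k$ sets, with repetitions allowed. These valuations are fractionally subadditive but need not be submodular. For submodular bidders the Poisson bound is known not to be tight at $\ell=1$ [11], and it was not known what replaces it. This is the question we study.

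An instance of *submodular welfare with supply $\ell$* has $n$ bidders and $m$ items. Each bidder $i$ has a *valuation*, that is, a monotone submodular function $f_i:2^{[m]}\to\mathbb R_+$ with $f_i(\emptyset)=0$. An *allocation* consists of sets $A_1,\dots,A_n$ such that each item lies in at most $\ell$ of them. We write $\mathrm{OPT}$ for the largest welfare $\sum_i f_i(A_i)$. The case $\ell=1$ is the classical problem.

Valuations are accessed through two kinds of queries. A *value query* returns $f_i(S)$. A *demand query* specifies prices $p\in\mathbb R_+^m$ and returns a set maximizing $f_i(S)-p(S)$, where $p(S)=\sum_{j\in S}p_j$. Ties are broken by an arbitrary fixed order on sets.

The *configuration LP* chooses a distribution $D_i$ over bundles for each bidder:
$$\mathrm{LP}=\max\ \sum_i \mathbb E_{S\sim D_i}f_i(S)\quad\text{subject to}\quad \sum_i x_{ij}\le \ell\ \ \forall j,\qquad x_{ij}:=\Pr_{S\sim D_i}[j\in S].\tag{1}$$
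Let $\alpha_{\ell,n}$ be the infimum of $\mathrm{OPT}/\mathrm{LP}$ over instances with $n$ bidders and supply $\ell$, and let $\alpha_\ell=\inf_n\alpha_{\ell,n}$.

### 1.1 Our Results and Techniques

Our first result is that the integrality gap can be attained efficiently.

**Theorem 1.** *For every fixed $\ell$ and $\varepsilon>0$, there is a randomized polynomial-time algorithm, using demand and value queries, whose expected welfare is at least $(\alpha_\ell-\varepsilon)\,\mathrm{LP}$. For every fixed $n$, the same holds with $\alpha_{\ell,n}$ in place of $\alpha_\ell$.*

No algorithm in this model does better, whether or not it uses the LP.

**Theorem 2.** *For all $\ell$, $n$ and $\varepsilon>0$, there is $c>0$ such that the following holds for infinitely many $m$. Every randomized algorithm that makes at most $e^{cm}$ demand and value queries has expected welfare at most $(\alpha_{\ell,n}+\varepsilon)\,\mathrm{OPT}$ on some instance with $n$ bidders, $m$ items and supply $\ell$.*

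Thus $\alpha_\ell$ is the approximation threshold of the problem. Our third result separates it from the Poisson bound by a substantial margin in the classical case.

**Theorem 3.** *We have $\alpha_1\ge 1-\tfrac12\big(e^{-1/2}+e^{-5/2}\big)>0.655$. This ratio is attained by a polynomial-time rounding of (1) that makes no further queries.*

**The Approximation Algorithm.** A bound on the integrality gap only asserts that a good allocation exists. To find one, we compress the instance to a constant number of bidders and items, while nearly preserving the LP value. The compressed instance is again submodular, so its optimum is at least $\alpha_\ell$ times its LP value, and we find that optimum by enumeration. This plan follows the variable folding of Raghavendra and Steurer [17] for constraint satisfaction.

The obstacle is that bidders cannot simply be merged, because the optimal welfare of a group is not a submodular function of the items it receives. We first sample the LP solution so that few bidders request each item. We then merge only bidders who no longer compete.

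**Hardness Result.** We take any gap instance, replace each item by many copies, and plant a hidden allocation whose value is almost the LP value. A bidder evaluates a set by drawing $S$ from her LP distribution. For an item in $S$ she counts only the copies planted for her, and for an item outside $S$ she counts only the other copies.

The smoothing technique of [15, 19] hides such a structure from value queries. The main point is that it is also hidden from demand queries. At prices chosen without knowledge of the planted allocation, the utility of any set is, up to a small error, at most an average of utilities available in the unplanted instance. After a tiny penalty, no set that reveals the planted allocation is demanded.

### 1.2 Related Allocation Problems and Prior Techniques

Let $\ell=1$. With value queries, the ratio $1-e^{-1}$ is achievable [18] and optimal [15]. With demand queries, Dobzinski and Schapira [7] obtained $1-e^{-1}$ from the configuration LP. Feige and Vondrák [11] improved this by a very small constant and gave an instance with integrality gap approximately $0.782$. Dobzinski and Vondrák [8] ruled out ratios above $1-\frac1{2e}\approx0.816$. Their bound applies to arbitrary communication, whereas Theorem 2 is specific to demand and value queries. To our knowledge, these were the best bounds available.

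For fractionally subadditive and subadditive bidders, the configuration LP gives the optimal ratios $1-e^{-1}$ and $1/2$; see [9]. For general supply, contention resolution [6] gives $\alpha_\ell\ge\rho_\ell$. Extensions of [3] to concave coverage appear in [2].

Two earlier results are close to ours. Feige, Feldman and Talgam-Cohen [10] proved by a minimax argument that a rounding oblivious to the valuations can match the integrality gap. That argument gives neither an efficient algorithm nor a lower bound for other algorithms. Badanidiyuru, Dobzinski and Oren [1] proved a tight demand-query bound for a single submodular function under a cardinality constraint, by hiding a set that is never demanded. Theorem 2 develops this idea into a reduction from arbitrary gap instances. In this respect it resembles Raghavendra's theorem [16], but it needs no complexity assumption.

### 1.3 Applications

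Combining our theorems with the gap example of [11], the optimal ratio for the classical problem lies between $0.655$ and approximately $0.782$.

For two bidders, the known algorithm achieves $13/17$ [11], and the known hardness bound is $17/18$ [8]. Since $\alpha_{1,2}\le5/6$ [11], Theorem 2 rules out every ratio above $5/6$ with demand queries.

Any future improvement on either side of the integrality gap now transfers automatically to an algorithm or to a query lower bound.

## 2 Approximation Algorithm for Submodular Welfare

Fix $\varepsilon\in(0,1/3)$, and set $K=\lceil4\varepsilon^{-3}\rceil$ and $L=\lceil2\ell^2K^2/\varepsilon\rceil$.

**Step 1. Solve the configuration LP.** Demand queries give a separation oracle for the dual of (1). Hence an optimal solution $(D_i)$ of polynomial support can be found in polynomial time [4].

**Step 2. Sample and color.** For each bidder $i$, draw $S_{i,1},\dots,S_{i,K}$ from $D_i$ and a uniform color $g(i)\in[L]$, all independently. Bidder $i$ *requests* the items of $\bigcup_cS_{i,c}$. An item $j$ is *good* if

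- at most $(1+\varepsilon)\ell K$ pairs $(i,c)$ satisfy $j\in S_{i,c}$, and
- the bidders requesting $j$ have distinct colors.

Let $\Gamma$ be the set of good items, and let $U_i$ be the set of good items requested by $i$.

**Step 3. Fold and enumerate.** The *pattern* of a good item $j$ is
$$\{(g(i),c):j\in S_{i,c}\}\subseteq[L]\times[K].$$
Let $B_\eta$ be the set of good items with pattern $\eta$. The *folded instance* has one item for each pattern that occurs, one bidder for each color, and supply $\ell$. The valuation of color $g$ is
$$h_g(\mathcal A)=\sum_{i:\,g(i)=g}f_i\Big(U_i\cap\bigcup_{\eta\in\mathcal A}B_\eta\Big).$$
Find an optimal allocation $(\mathcal A_g)$ of the folded instance by enumeration. Give bidder $i$ the set $U_i\cap\bigcup_{\eta\in\mathcal A_{g(i)}}B_\eta$.

The folded instance has at most $2^{L\cdot2^{LK}}$ allocations. This number is very large, but it depends only on $\ell$ and $\varepsilon$.

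### 2.1 Preliminaries

For a valuation $f$ and a set $S$, put $w_j^S=f(S\cap[j])-f(S\cap[j-1])$. These numbers are nonnegative and sum to $f(S)$. By submodularity,
$$f(T)\ge\sum_{j\in T}w_j^S\qquad\text{for all }T\subseteq S.\tag{2}$$
Taking expectations gives the following standard fact.

**Lemma 2.1.** *If a random subset $T$ of $S$ contains each element of $S$ with probability at least $q$, then $\mathbb Ef(T)\ge qf(S)$.*

The *multilinear extension* of $f$ is $F(z)=\mathbb Ef(Z)$, where $Z$ contains each $j$ independently with probability $z_j$. Its first partial derivatives are nonnegative, and its second partial derivatives are nonpositive.

The next lemma is needed only for Theorem 3. It adapts the Poisson clock argument of [5] to running times that vary across items.

**Lemma 2.2.** *Let $S$ be a random set, and put $x_j=\Pr[j\in S]$ and $w_j=\mathbb Ew_j^S$. Let $\lambda\in[0,\infty]^m$, with $\lambda_j=0$ whenever $x_j=0$. If $y\in[0,1]^m$ satisfies $y_j\ge1-e^{-\lambda_jx_j}$ for all $j$, then*
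$$F(y)\ge\sum_jw_j\,(1-e^{-\lambda_j}).$$

*Proof.* By taking limits, we may assume that $\Lambda=\max_j\lambda_j$ is finite. For $s\in[0,\Lambda]$, let
$$R_s=\{j:s>\Lambda-\lambda_j\},\qquad z_j(s)=1-e^{-x_j(s-\Lambda+\lambda_j)_+}.$$
Let $Z$ have independent marginals $z(s)$ and be independent of $S$. Except at finitely many $s$,
$$\frac{d}{ds}F(z(s))=\sum_{j\in R_s}x_j\,\mathbb E\big[f(Z\cup\{j\})-f(Z)\big]\ge\mathbb E\big[f(Z\cup(S\cap R_s))-f(Z)\big].$$
By monotonicity and (2), the right side is at least $\sum_{j\in R_s}w_j-F(z(s))$. Integrating,
$$F(y)\ge F(z(\Lambda))\ge\int_0^\Lambda e^{s-\Lambda}\sum_{j\in R_s}w_j\,ds=\sum_jw_j(1-e^{-\lambda_j}).\qquad\square$$

### 2.2 Proof of Theorem 1

Each $h_g$ is a valuation, since restricting, bundling and adding all preserve monotonicity and submodularity. A good item is requested by at most one bidder of each color. Hence Step 3 outputs a feasible allocation, and its welfare is the optimum $\mathrm{OPT}'$ of the folded instance.

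Let $\mathrm{LP}'$ be the LP value of the folded instance. By the definition of $\alpha_\ell$, we have $\mathrm{OPT}'\ge\alpha_\ell\,\mathrm{LP}'$. The theorem therefore follows from the next lemma, after rescaling $\varepsilon$.

**Lemma 2.3.** *We have $\mathbb E\,\mathrm{LP}'\ge(1-3\varepsilon)\,\mathrm{LP}$.*

*Proof.* For each $c\in[K]$, let color $g$ take the set $\{\eta:(g,c)\in\eta\}$ with probability $\frac1{(1+\varepsilon)K}$. With the remaining probability it takes the empty set. The load on a pattern $\eta$ is $|\eta|/((1+\varepsilon)K)\le\ell$, so this solution is feasible. By monotonicity,
$$\mathrm{LP}'\ge\frac1{(1+\varepsilon)K}\sum_{i,c}f_i(S_{i,c}\cap\Gamma).\tag{3}$$

Condition on $S_{i,c}=S$ and fix $j\in S$. The number $N$ of other sampled sets containing $j$ is a sum of independent indicators. Its mean and variance are at most $\ell K$. Since $\varepsilon\ell K\ge2$, Chebyshev's inequality gives
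$$\Pr\big[N+1>(1+\varepsilon)\ell K\big]\le\frac{\ell K}{(\varepsilon\ell K/2)^2}\le\varepsilon.$$
Outside this event, at most $2\ell K$ bidders request $j$. Two of them share a color with probability at most $2\ell^2K^2/L\le\varepsilon$.

Thus $j$ is good with conditional probability at least $1-2\varepsilon$. Lemma 2.1 gives
$$\mathbb Ef_i(S_{i,c}\cap\Gamma)\ge(1-2\varepsilon)\,\mathbb E_{S\sim D_i}f_i(S).$$
Substituting into (3) proves the claim. $\square$

For fixed $n$, take $L=n$ and $g(i)=i$. The folded instance then has $n$ bidders, and the same proof gives $\alpha_{\ell,n}$. This completes the proof of Theorem 1.

**Corollary 2.4.** *There is an algorithm that, given $\ell$ and $\varepsilon$, computes $\alpha_\ell$ to within $3\varepsilon$.*

*Proof.* Let $\beta$ be the integrality gap for $L$ bidders and $2^{LK}$ items. Clearly $\alpha_\ell\le\beta$. Every instance satisfies
$$\mathrm{OPT}\ge\mathbb E\,\mathrm{OPT}'\ge\beta\,\mathbb E\,\mathrm{LP}'\ge(1-3\varepsilon)\beta\,\mathrm{LP},$$
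so $\alpha_\ell\ge(1-3\varepsilon)\beta$.

To compute $\beta$, consider each vertex of the polytope in (1). Minimize the largest welfare of an allocation over all valuations for which that vertex has value $1$. This is a finite linear program in the numbers $f_i(S)$. The least optimum among the feasible programs is $\beta$. $\square$

### 2.3 An Explicit Bound: Proof of Theorem 3

Let $\ell=1$, and fix a solution of (1). Half of the bidders will claim whole bundles, and the other half will share the remaining items. Splitting the bidders into two groups goes back to [11]. The exponential attenuation in the first phase is as in Lee and Singla [13].

1. Each bidder $i$ draws a uniform time $t_i\in[0,1]$. She is *early* if $t_i<1/2$, and *late* otherwise.
2. An early bidder draws $S_i\sim D_i$ and *claims* each $j\in S_i$ with probability $e^{-x_{ij}t_i}$. A claimed item goes to its earliest claimant.
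3. Each unclaimed item $j$ goes to a late bidder, chosen with probability proportional to $v_{ij}=x_{ij}e^{-x_{ij}}$. It is discarded if all these weights vanish.

All random choices are independent. Fix a bidder $i$, and let $V_i=\mathbb E_{S\sim D_i}f_i(S)$.

**Early bidders.** For $t\le1/2$, bidder $k$ claims $j$ before time $t$ with probability
$$\int_0^tx_{kj}e^{-x_{kj}s}\,ds=1-e^{-x_{kj}t}.$$
Given $t_i=t<1/2$ and $S_i$, bidder $i$ therefore wins each $j\in S_i$ with probability $\prod_ke^{-x_{kj}t}\ge e^{-t}$. By Lemma 2.1, this phase contributes at least
$$V_i\int_0^{1/2}e^{-t}\,dt=(1-e^{-1/2})\,V_i\tag{4}$$
to her expected value.

**Late bidders.** Condition on $i$ being late. Given the first two steps, she receives the items independently, with some probabilities $y_j$. Put $\lambda_j=-\ln(1-y_j)/x_{ij}$ if $x_{ij}>0$, and $\lambda_j=0$ otherwise.

**Lemma 2.5.** *If $x_{ij}>0$, then $\mathbb E[1-e^{-\lambda_j}]\ge e^{-1/2}(1-e^{-2})$.*

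*Proof.* We drop the index $j$ and write $x=x_i$ and $X=\sum_{k\ne i}x_k\le1-x$. The item is unclaimed with probability $e^{-X/2}$. We condition on this event until the last step.

Under this conditioning, the bidders $k\ne i$ are late independently, with probabilities $e^{x_k/2}/2$. Let $Y$ be the sum of $v_k$ over the late bidders $k\neq i$. Then
$$2\,\mathbb EY=\sum_{k\ne i}x_ke^{-x_k/2}\le1-x,\qquad 4\operatorname{Var}Y\le\sum_{k\ne i}x_k^2e^{-2x_k}\le s,$$
where $s:=\sum_{k\ne i}x_k(1-e^{-x_k})\le X^2$. By Cauchy–Schwarz, $(2\,\mathbb EY)^2\le X(X-s)$. Hence
$$4\,\mathbb EY^2\le X^2+(1-X)s\le X^2(2-X)\le(1-x)^2(1+x).$$
The last step holds because $X^2(2-X)$ is increasing on $[0,1]$.

We have $y=v_i/(v_i+Y)$. The inequality $\ln(1+u)\ge u/(1+u/2)$ gives $\lambda\ge1/W$, where $W=e^xY+x/2$. This also holds when $Y=0$, since then $\lambda=\infty$.

Let $u=e^x(1-x)$, and note that $0\le u\le1-x^2/2$. The moment bounds above yield
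$$4\,\mathbb EW^2\le u^2(1+x)+2xu+x^2\le1+3x-2x^3+\tfrac14x^4+\tfrac14x^5\le1+3x-\tfrac32x^3.$$
On the other hand,
$$(e^2-1)(1-e^{-x/2})\ge6.38\Big(\frac x2-\frac{x^2}8\Big)\ge3.19x-0.8x^2\ge3x-\tfrac32x^3,$$
because $0.19-0.8x+1.5x^2$ has negative discriminant. Therefore
$$4\,\mathbb EW^2\le e^2-(e^2-1)e^{-x/2}.$$

Since $\lambda^2e^{-\lambda}\le4e^{-2}$ for all $\lambda\ge0$, we obtain
$$\mathbb E[1-e^{-\lambda}]\ge1-4e^{-2}\,\mathbb EW^2\ge(1-e^{-2})e^{-x/2}.$$
To remove the conditioning, multiply by $e^{-X/2}$ and use $X+x\le1$. $\square$

The weights $w_j$ in Lemma 2.2 depend only on $f_i$ and $D_i$. They sum to $V_i$ and vanish when $x_{ij}=0$. Lemmas 2.2 and 2.5 thus show that a late bidder has expected value at least $e^{-1/2}(1-e^{-2})V_i$.

She is late with probability $1/2$. Together with (4), her expected value is at least
$$\Big(1-e^{-1/2}+\tfrac12e^{-1/2}(1-e^{-2})\Big)V_i=\Big(1-\tfrac12\big(e^{-1/2}+e^{-5/2}\big)\Big)V_i.$$
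Summing over the bidders proves Theorem 3.

## 3 Hardness of Approximating Submodular Welfare

Fix an instance with $n$ bidders, $r$ items and supply $\ell$, scaled so that $\mathrm{LP}=1$. Let $\gamma$ be its optimal welfare. We can choose the instance so that $\gamma$ is arbitrarily close to $\alpha_{\ell,n}$. It therefore suffices to rule out every ratio above $\gamma$.

In this section $\varepsilon>0$ is a small rational number, chosen after the instance. Take an optimal vertex solution of (1), which is rational. Modify each $D_i$ as follows: with probability $\varepsilon$, replace the sampled set by $[r]$ with probability $1/(2n)$, and by $\emptyset$ otherwise. The resulting solution is rational and feasible, and its value is at least $1-\varepsilon$. Moreover,
$$x_*:=\min_{i,j}\min\{x_{ij},1-x_{ij}\}>0.$$

The letter $C$ denotes constants that depend only on this instance, on $\varepsilon$, and on the fixed function $\chi$ below. We write $|\cdot|$ for the Euclidean norm of a vector.

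### 3.1 The Gadget

Fix a bidder and drop the index $i$. Let $F$ be the multilinear extension of her valuation, and put
$$B(z)=F(z)+\varepsilon\big(1-e^{-\sum_jz_j}\big),\qquad z\in[0,1]^r.$$
For $a,b\in[0,1]^r$ and $S\subseteq[r]$, define
$$t_j=x_ja_j+(1-x_j)b_j,\qquad z_j^S=\begin{cases}a_j&\text{if }j\in S,\\ b_j&\text{if }j\notin S.\end{cases}$$
We compare the two functions
$$H(a,b)=B(t),\qquad G(a,b)=\mathbb E_{S\sim D}\,B(z^S).$$

All first partial derivatives of $G$ are nonnegative, and all second partial derivatives are nonpositive. For $H$, they are at least $\sigma$ and at most $-\sigma$, respectively, where $\sigma=\varepsilon e^{-r}x_*^2$.

**Lemma 3.1.** *The difference $\Delta=G-H$ satisfies $|\nabla\Delta|\le C|a-b|$ and $|\Delta|\le C|a-b|^2$.*

*Proof.* Since $\Pr[j\in S]=x_j$,
$$\frac{\partial\Delta}{\partial a_j}=\mathbb E\Big[\mathbf 1_{j\in S}\big(\partial_jB(z^S)-\partial_jB(t)\big)\Big].$$
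The same formula holds for $b_j$ with $\mathbf 1_{j\notin S}$. As $B$ is smooth and $|z^S-t|\le|a-b|$, the first bound follows. For the second, note that $\Delta(t,t)=0$ and integrate along the segment from $(t,t)$ to $(a,b)$. $\square$

We interpolate between $H$ and $G$ on a logarithmic scale, in the manner of [19]. Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $\delta\in(0,1/e)$, let
$$\theta(a,b)=(1-\varepsilon)\,\chi\Big(\frac{\ln|a-b|}{\ln\delta}\Big),$$
with $\theta=0$ when $a=b$. Thus $\theta=0$ for $|a-b|\le\delta$, and $\theta=1-\varepsilon$ for $|a-b|\ge1$. Our gadget is
$$\widehat G=(1-\theta)H+\theta\,(G-\delta^2).\tag{5}$$
The penalty $\delta^2$ will make every revealing set strictly suboptimal in a demand query.

**Lemma 3.2.** *If $\delta$ is sufficiently small, then all first partial derivatives of $\widehat G$ are nonnegative and all second partial derivatives are nonpositive.*

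*Proof.* For any two coordinate derivatives $\partial$ and $\partial'$, possibly equal,
$$\partial\widehat G=(1-\theta)\,\partial H+\theta\,\partial G+(\Delta-\delta^2)\,\partial\theta,$$
$$\partial\partial'\widehat G=(1-\theta)\,\partial\partial'H+\theta\,\partial\partial'G+\partial\theta\,\partial'\Delta+\partial'\theta\,\partial\Delta+(\Delta-\delta^2)\,\partial\partial'\theta.$$
Since $1-\theta\ge\varepsilon$, the first two terms sum to at least $\varepsilon\sigma$ in the first line, and to at most $-\varepsilon\sigma$ in the second.

The remaining terms vanish unless $\delta\le|a-b|\le1$. In that range,
$$|\partial\theta|\le\frac C{|a-b|\ln(1/\delta)},\qquad|\partial\partial'\theta|\le\frac C{|a-b|^2\ln(1/\delta)},\qquad|\Delta-\delta^2|\le C|a-b|^2.$$
By Lemma 3.1, the remaining terms in each line total at most $C/\ln(1/\delta)$ in absolute value. This is less than $\varepsilon\sigma$ for small $\delta$. $\square$

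Fix one such $\delta$ for all bidders, with $\delta^2\le\varepsilon$.

### 3.2 The Reduction

**Ground Set.** Let $M$ be a large integer such that every $x_{ij}M$ is an integer. The new instance has $m=rM$ items, divided into classes $C_1,\dots,C_r$ of size $M$. The supply is still $\ell$.

**Planted Allocation.** Arrange each class $C_j$ around a circle in a uniformly random order. Going around the circle, assign consecutive arcs $O_{1j},\dots,O_{nj}$ of sizes $x_{1j}M,\dots,x_{nj}M$.

Since $\sum_ix_{ij}\le\ell$, each item lies in at most $\ell$ arcs. Hence the sets $O_i=\bigcup_jO_{ij}$ form an allocation. Each $O_{ij}$ is a uniformly random subset of $C_j$ of its size.

**Valuations.** For a bidder $i$ and a set $T$, let
$$a_j=\frac{|T\cap O_{ij}|}{x_{ij}M},\qquad b_j=\frac{|T\cap(C_j\setminus O_{ij})|}{(1-x_{ij})M}.$$
The corresponding vector $t$ has entries $t_j=|T\cap C_j|/M$. Define the *planted* and *unplanted* valuations by
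$$\widehat f_i(T)=\widehat G_i(a,b),\qquad f_i^\circ(T)=H_i(a,b)=B_i(t).$$

Both functions vanish on the empty set. Adding an item increases one coordinate of $(a,b)$ by a fixed step. The signs of the derivatives therefore make both functions monotone and submodular. The unplanted valuations do not depend on the planted allocation.

### 3.3 Proof of Theorem 2

#### 3.3.1 Completeness

The set $O_i$ has $a=\mathbf 1$ and $b=\mathbf 0$. Hence $\theta=1-\varepsilon$ and $G_i(a,b)\ge\mathbb E_{S\sim D_i}f_i(S)$. Since $H_i\ge0$, the optimum of the planted instance satisfies
$$\widehat{\mathrm{OPT}}\ge(1-\varepsilon)(1-\varepsilon-n\varepsilon).\tag{6}$$
By symmetry, this optimum is the same for every choice of the random orders.

#### 3.3.2 Soundness

**Lemma 3.3.** *Every allocation has welfare at most $\gamma+n\varepsilon$ under the unplanted valuations.*

*Proof.* An allocation gives vectors $t^1,\dots,t^n\in[0,1]^r$ with $\sum_it^i_j\le\ell$ for every $j$. Independently for each original item $j$, lay consecutive arcs of lengths $t_j^1,\dots,t_j^n$ around a circle of length $1$. Give $j$ to the owners of the arcs containing a uniformly random point.

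The result is an allocation of the original instance, with expected welfare $\sum_iF_i(t^i)$. This sum is therefore at most $\gamma$. Finally, $B_i\le F_i+\varepsilon$. $\square$

It remains to show that queries do not distinguish the two instances. For a small constant $\zeta>0$, call a set $A$ *balanced* if
$$\big|\,|A\cap O_{ij}|-x_{ij}|A\cap C_j|\,\big|\le\zeta M\qquad\text{for all }i,j.$$
By Hoeffding's inequality for sampling without replacement [12], a fixed set is unbalanced with probability at most $2nr\,e^{-2\zeta^2M}$.

A balanced set has $|a_j-b_j|\le\zeta/x_*^2$ for every bidder and every $j$. We take $\zeta\le\delta x_*^2/\sqrt r$. Then $\theta=0$ on balanced sets, and so
$$\widehat f_i(A)=f_i^\circ(A)\qquad\text{for every balanced }A.\tag{7}$$
This handles value queries. The next lemma handles demand queries.

**Lemma 3.4.** *The following holds if $\zeta$ is sufficiently small and $M$ is sufficiently large. Fix a bidder and prices $p\ge0$, and let $T^\circ$ be her answer to this demand query in the unplanted instance. Suppose that $T^\circ$ is balanced, and that $A_\lambda=\{u:p_u\le\lambda\}$ is balanced for every $\lambda\ge0$. Then her answer in the planted instance is also $T^\circ$.*

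*Proof.* Drop the index $i$, and let $U=f^\circ(T^\circ)-p(T^\circ)$. We first show that every set $T$, with coordinates $(a,b)$, satisfies
$$G(a,b)-p(T)\le U+\delta^2/2.\tag{8}$$

Put $n_j(\lambda)=|A_\lambda\cap C_j|$. For real $s\le M$, define
$$P_j(s)=\int_0^\infty\big(s-n_j(\lambda)\big)_+\,d\lambda.$$
This function is nondecreasing and vanishes for $s\le0$. For an integer $s\in[0,M]$, it is the total price of the $s$ cheapest items of $C_j$.

Let $\eta=\zeta/x_*$, and write $O^{(j)}$ for the bidder's planted arc in $C_j$. Balance gives $|A_\lambda\cap O^{(j)}|\le x_j(n_j(\lambda)+\eta M)$. Therefore
$$p(T\cap O^{(j)})=\int_0^\infty\big|(T\cap O^{(j)})\setminus A_\lambda\big|\,d\lambda\ge x_j\,P_j\big((a_j-\eta)M\big).$$
In the same way, the items of $T$ in $C_j\setminus O^{(j)}$ cost at least $(1-x_j)\,P_j((b_j-\eta)M)$. Since $j\in S$ with probability exactly $x_j$, summing over the classes gives
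$$p(T)\ge\mathbb E_{S\sim D}\sum_jP_j\big((z_j^S-\eta)M\big).$$

For each $S$, let $T^S$ consist of the $\max\{0,\lfloor(z_j^S-\eta)M\rfloor\}$ cheapest items of each class $C_j$. The last display shows that $p(T)\ge\mathbb E\,p(T^S)$. Since $B$ is Lipschitz, we also have $B(z^S)\le f^\circ(T^S)+C(\eta+1/M)$. Thus
$$G(a,b)-p(T)\le\mathbb E\big[f^\circ(T^S)-p(T^S)\big]+C(\eta+1/M)\le U+C(\eta+1/M).$$
This proves (8) for small $\zeta$ and large $M$.

Combining (5) and (8), every set $T$ satisfies
$$\widehat f(T)-p(T)\le(1-\theta)\,U+\theta\,(U-\delta^2/2).$$
A set with $\theta>0$ therefore has planted utility strictly below $U$. A set with $\theta=0$ has the same utility in both instances. Since $T^\circ$ is balanced, it has $\theta=0$ and attains $U$.

So every planted maximizer is an unplanted maximizer, and $T^\circ$ is a planted maximizer. The fixed tie-breaking order again selects $T^\circ$. $\square$

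Now fix $\zeta$, and consider an algorithm making at most $q=e^{\zeta^2M}$ queries. Fix its random bits and run it on the unplanted instance. Its queries, the answers it receives and its output are then independent of the planted allocation.

We require the following sets to be balanced:

- the set in each value query;
- for each demand query, its answer and the at most $m+1$ distinct sets $A_\lambda$;
- the $n$ output sets.

The probability that one of these sets is unbalanced is at most
$$\big(q(m+2)+n\big)\cdot2nr\,e^{-2\zeta^2M}=o(1)\qquad\text{as }M\to\infty.$$

If all of them are balanced, then (7) and Lemma 3.4 show inductively that the algorithm runs identically on the planted instance. By (7) and Lemma 3.3, its welfare is then at most $\gamma+n\varepsilon$. In every case its welfare is at most $\widehat{\mathrm{OPT}}$.

Average over the random bits and use (6). For some choice of the planted allocation, the algorithm's expected approximation ratio is at most
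$$\frac{\gamma+n\varepsilon}{(1-\varepsilon)(1-\varepsilon-n\varepsilon)}+o(1).$$
This is arbitrarily close to $\gamma$ when $\varepsilon$ is small and $M$ is large. Since $q=e^{cm}$ with $c=\zeta^2/r$, Theorem 2 follows. $\square$

## 4 Concluding Remarks

For submodular bidders, demand queries achieve exactly the ratio that the configuration LP guarantees. The exact value of that ratio remains unknown. Corollary 2.4 computes it in principle, but the programs involved are far too large to solve. A closed form, even for two bidders, would be very interesting.

A second question is whether general communication can beat $\alpha_1$. Our lower bound does not extend directly, since a bidder who may send arbitrary messages can announce her planted bundle. Any protocol with polynomial communication and a better ratio would separate communication from demand queries for this problem.
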